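\documentclass[11pt,leqno]{amsart}

\usepackage[all]{xy}
\usepackage{amssymb,amsmath,a4wide}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\tE}{\tilde{\mathcal E}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHs}{\mathrm{SH}^{S^1}}
\newcommand{\DMt}{\widetilde{\mathrm{DM}}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\KMW}{\mathrm K^{\mathrm{MW}}}
\newcommand{\sKMW}{\mathbf K^{\mathrm{MW}}}
\newcommand{\sKM}{\mathbf K^{\mathrm M}}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
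\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}

\numberwithin{equation}{thm}

\title{Bass--Tate transfers and $\mathrm{MW}$-correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove, over every perfect field, Morel's conjecture that the Bass--Tate transfers on the contraction of a strictly $\AA^1$-invariant sheaf are independent of the choice of generators. It follows that the conjecture of Bachmann and Yakerson on $\GG$-stabilization fails in weight one. In characteristic zero, we show that quadratic extensions are the only obstruction, and that Morel's conjecture holds after inverting $2$ exactly when the base field is not formally real.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
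\tableofcontents

\section*{Introduction}

Our purpose is to decide whether the contraction $M_{-1}$ of a strictly $\AA^1$-invariant sheaf $M$ carries canonical transfers, like those of the $\MW$-sheaves of D\'eglise and Fasel \cite{DF}. Following Bass and Tate \cite{BT}, Morel attaches to a finite extension $F(x)/F$ a homomorphism $\Tr_x:M_{-1}(F(x))\to M_{-1}(F)$. He proves that on a double contraction $M_{-2}$ these maps and their composites do not depend on the generators \cite[Chapter 4]{Morel12}. The same assertion for $M_{-1}$ is known as Morel's conjecture on Bass--Tate transfers, and is the subject of \cite{Feld}. It is closely tied to $\GG$-stabilization. Bachmann and Yakerson conjectured in \cite{BY} that for every $d\geq 1$ the categories of $d$-effective $S^1$-spectra and of $d$-effective $\PP^1$-spectra have the same heart. Bachmann \cite{Bachmann} deduced this from the existence of transfers on $M_{-d}$ for $d\geq 3$, and for $d=2$ in characteristic zero. The sheaf $M$ itself may have no transfers \cite[\S 2]{Levine}, and the case $d=1$ remained open. We prove that both conjectures are false over every perfect field, algebraically closed fields included (Theorem \ref{thm:main} and Corollary \ref{cor:BY}).

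The functor of \cite[\S 2]{DF} turns a framed correspondence into a finite $\MW$-correspondence. The map $\Tr_x$ is the action of a framed correspondence of level one, whose image under this functor does not depend on $x$. A counterexample therefore detects something that the functor forgets. Section \ref{sec:transfers} explains this, and gives a first counterexample, an explicit extension of a torus by a quotient of $\sKM_2$. Over $\QQ$, it distinguishes the generators $i$ and $-i$ of $\QQ(i)$.

In Section \ref{sec:Weil}, we construct a general invariant. Weil restriction along a quadratic extension $L/F$ becomes an exact functor on $S^1$-spectra once $\spec L$ has been killed. The reason is the property of henselian schemes on which the fundamental lemma of \cite{DF} also rests. The invariant takes values in motivic homology, or in $\MW$-motivic cohomology, modulo norms. The construction is modelled on the geometric fixed points of a norm in equivariant topology \cite{HHR}. Weil restriction of cycles and of motivic spectra is studied in \cite{Karpenko} and \cite{BH}, and the reduced \v Cech object that we use is Voevodsky's \cite{Voevodsky}. In Section \ref{sec:counter}, we show that the invariant is non-zero for a suitable abelian surface, by an argument in the style of Bloch and Srinivas \cite{BS}, and deduce the main theorem. We also find that for a general sheaf $M$, the usual formula for the differential of the Rost--Schmid complex \cite[Chapter 5]{Morel12} is incorrect at the node of a plane curve (Corollary \ref{cor:RS}).

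Section \ref{sec:positive} contains the positive results. If the transfers on $M_{-1}$ are well defined for separable quadratic extensions, then they are well defined and transitive for all separable extensions (Theorem \ref{thm:quadratic}). This is always so when $M$ has no $2$-torsion and the base field is not formally real. Feld states the conjecture with rational coefficients as a theorem in \cite{Feld}. Formally real fields have to be excluded from that statement, since over them our counterexample survives rationalization. We do not treat inseparable extensions, and we make no claim about the conservativity of $\GG$-stabilization.

\section*{Conventions}

The base field $k$ is perfect. Sheaves are Nisnevich sheaves on smooth $k$-schemes, extended to essentially smooth schemes by taking colimits. In Conjecture \ref{conj:Morel} and in Section \ref{sec:positive}, the field $F$ ranges over the finitely generated extensions of $k$.

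For a field $F$, we write $\SHs(F)$ and $\SH(F)$ for the stable $\infty$-categories of motivic $S^1$-spectra and $\PP^1$-spectra, and $[-,-]$ for homotopy classes of maps. We omit infinite suspensions and abbreviate $(\spec L)_+$ to $L_+$. We put $T=\AA^1/\GG$, and identify $(\PP^1,\infty)$ with $T$ by collapsing the complement of $0$. Multiplication by a unit $u$ is an automorphism $m_u$ of $T$. In $\SH(F)$ it is given by an endomorphism $\langle u\rangle$ of the unit object, so it commutes with all morphisms. One has $\langle u\rangle^2=1$, and $\langle u\rangle$ acts trivially on motivic homology.

\section{Transfers on contracted sheaves}\label{sec:transfers}

\subsection{Reminder on strictly $\AA^1$-invariant sheaves}

\begin{num}\label{num:basic}
The strictly $\AA^1$-invariant sheaves form the heart of a $t$-structure on $\SHs(k)$, for which suspension spectra are non-negative \cite{Morel05}. The contraction $M_{-1}(S)=M(\GG\times S)/M(S)$ is an exact endofunctor of this heart, and
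\[
M_{-1}(S)=\HH^1_{0\times S}(\AA^1_S,M)=[T\wedge S_+,\Sigma M].
\]

On an essentially smooth scheme $X$, the Cousin complex, with terms $\bigoplus_{z\in X^{(i)}}\HH^i_z(X,M)$, is a resolution of $M$ for the Zariski topology (\cite{CTHK}, and \cite{HK} if $k$ is finite). In particular, a section of $M$ is determined by its generic value. A generic section extends to $X$ as soon as it extends to the henselization of $X$ at each point of codimension one.
\end{num}

\begin{num}\label{num:universal}
For a smooth $k$-scheme $Y$, let $M^Y$ be the zeroth homotopy sheaf of $\GG\wedge Y_+\in\SHs(k)$. Over a field $F$, a strictly $\AA^1$-invariant sheaf has no higher cohomology on $\GG$. Consequently
\begin{equation}\label{eq:universal}
M^Y_{-1}(F)=[T,T\wedge (Y_F)_+]_{\SHs(F)}.
\end{equation}
For $Y=\spec k$ one has $M^Y=\sKMW_1$ by \cite[Theorem 3.37]{Morel12}, so that $[T,T]_{\SHs(F)}=\GW(F)$.
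\end{num}

\subsection{Bass--Tate transfers}

\begin{num}\label{num:collapse}
Let $S'\to S$ be finite \'etale, and let $x\in\OO(S')$ generate $\OO_{S'}$ as an $\OO_S$-algebra. Then $x$ identifies $S'$ with a closed subscheme $Z$ of the affine line $\AA^1_S$, whose coordinate we call $t$. The \'etale morphism $\AA^1_{S'}\to\AA^1_S$ maps the section $\{t=x\}$ isomorphically onto $Z$. Excision and the coordinate $t-x$ give the \emph{collapse map}
\[
c_x:T\wedge S_+\simeq(\PP^1,\infty)\wedge S_+\longrightarrow \PP^1_S/(\PP^1_S\setminus Z)\simeq T\wedge S'_+ .
\]
It has the following properties.
\begin{enumerate}
\item[(C1)] It is compatible with base change in $S$.
\item[(C2)] If $S'$ is a disjoint union, the components of $c_x$ are the collapse maps of the pieces.
\item[(C3)] One has $c_{x+a}=c_x$ for $a\in\OO(S)$. In particular $c_x$ is the identity when $S'=S$.
\item[(C4)] One has $c_{ux}\circ m_u=m_u\circ c_x$ for $u\in\OO(S)^\times$.
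\end{enumerate}
Property (C3) follows from (C1) by homotopy invariance, and (C4) is obtained from the automorphism $t\mapsto ut$ of $\PP^1$.
\end{num}

\begin{df}
Let $M$ be strictly $\AA^1$-invariant. The \emph{Bass--Tate transfer} $\Tr_x:M_{-1}(S')\to M_{-1}(S)$ is composition with $c_x$.
\end{df}

For a separable field extension $F(x)/F$, with minimal polynomial $p$, the local parameter $t-x$ agrees to first order with $p/p'(x)$. Thus $\Tr_x$ is Morel's geometric transfer, normalized as in \cite[Chapter 4]{Morel12} by the factor $\langle p'(x)\rangle$. There is a variant for inseparable $x$, which we will not need. For $E=F(x_1,\ldots,x_r)$, let $\Tr_{x_1,\ldots,x_r}$ be the composite of the transfers along the successive simple extensions.

\begin{conj}[Morel, see \cite{Feld}]\label{conj:Morel}
For every strictly $\AA^1$-invariant sheaf $M$ and every finite extension $E/F$, the map $\Tr_{x_1,\ldots,x_r}:M_{-1}(E)\to M_{-1}(F)$ is independent of the generators $x_1,\ldots,x_r$.
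\end{conj}

\begin{rem}\label{rem:framed}
The data of Paragraph \ref{num:collapse} form a framed correspondence of level one from $S$ to $S'$. Its support is $Z$, its \'etale neighborhood is an open subscheme of $\AA^1_{S'}$, and its framing is $t-x$. The functor of \cite[Proposition 2.1.12]{DF} sends it to the transposed graph of $S'\to S$, with the form $\langle 1\rangle$; this is the computation of \cite[Example 2.1.11]{DF}. That $\MW$-correspondence does not involve $x$. Hence, if $\Tr_x$ depends on $x$, no structure of $\MW$-sheaf on $M_{-1}$ induces the Bass--Tate transfers.

In the same way, (C4) shows that $c_{ux}=c_x$ after $\PP^1$-stabilization.
\end{rem}

\subsection{A first example}

\begin{num}
Let $L=k(x)$ be a quadratic extension. The torus $P=R_{L/k}\GG$ is open in the affine plane $V=R_{L/k}\AA^1$. Let $C_n$ be the cokernel of the norm $R_{L/k}\sKM_n\to\sKM_n$. This sheaf is strictly $\AA^1$-invariant, is killed by $2$, and vanishes on fields containing $L$. Moreover $(C_n)_{-1}=C_{n-1}$.

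Embed $P$ in $\mathrm{SL}_3$ by letting $z$ act on $L\oplus k$ as $(z,N(z)^{-1})$. The Steinberg group provides a central extension of sheaves of $\mathrm{SL}$ by $\sKM_2$ (see \cite{Milnor}, and \cite{BD} for its restrictions to tori). Pulling back to $P$ and pushing out to $C_2$, we get a central extension
\[
0\to C_2\to M\to P\to 0.
\]
\end{num}

\begin{prop}\label{prop:example}
The sheaf $M$ is commutative and strictly $\AA^1$-invariant. There is an element $\alpha\in M_{-1}(L)$ such that, for every $u\in k^\times$, the difference $\Tr_x(\alpha)-\Tr_{ux}(\alpha)$ is the class of $u$ in the subgroup $C_1(k)=k^\times/N(L^\times)$ of $M_{-1}(k)$.
\end{prop}

\begin{proof}
The commutator is a section of $C_2$ over $P\times P$. The complement of $P\times P$ in $V\times V$ consists of two divisors whose function fields contain $L$, and $C_1$ vanishes on these fields. The commutator therefore extends to $V\times V$. It is then constant, hence zero. So $M$ is an abelian extension of strictly $\AA^1$-invariant sheaves, and is itself strictly $\AA^1$-invariant.

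The group $M_{-1}(L)=P_{-1}(L)=\ZZ^2$ is the cocharacter lattice of $P_L$, on which $m_u$ acts trivially. Put $\alpha=(1,0)$ and $\beta=\Tr_{ux}(\alpha)$. By (C4), we have $\Tr_x(\alpha)=m_u^*\beta$. By (C1)--(C3), the restriction of $\beta$ to $L$ is $(1,1)$. Thus $\beta$ is represented by a lift $\GG\to M$ of the inclusion $\GG\subset P$.

This inclusion sends $t$ to $\mathrm{diag}(t,t,t^{-2})$. In the notation of \cite[\S 9]{Milnor}, one lift is $h(t)=h_{13}(t)h_{23}(t)$. Each of the two factors is multiplicative up to a symbol $\{u,t\}^{\pm1}$, and their commutator contributes a third symbol. As $2C_2=0$, we obtain $h(ut)=h(u)+h(t)+\{u,t\}$ in $M$. This says that $m_u^*h-h$ is the class of $u$. Finally, $\beta-h$ lies in $C_1(k)$, where $m_u$ acts trivially.
\end{proof}

This example needs a quadratic extension of the base field itself. The next two sections remove that restriction, and do not depend on Proposition \ref{prop:example}.

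\section{Weil restriction of $S^1$-spectra}\label{sec:Weil}

\subsection{Definitions and basic properties}

\begin{num}
In this section $F$ is any field, and $L/F$ is a separable quadratic extension with involution $\sigma$. For a smooth quasi-projective $F$-scheme $X$, we put $RX=R_{L/F}(X_L)$. This is the smooth $F$-scheme with $RX(S)=X(S_L)$. There is a natural diagonal morphism $X\to RX$.

Let $\cE$ be the \v Cech simplicial scheme of $\spec L\to\spec F$, and let $\tE$ be the cofiber of $\cE_+\to S^0$. For a henselian local $F$-scheme $S$, there are two possibilities. Either $S_L=S\sqcup S$, and the stalk of $\tE$ at $S$ is contractible. Or $S_L$ is henselian local, and the stalk is $S^0$. In the second case we call $S$ \emph{inert}. In particular, $\tE\wedge X_+$ is contractible when $X$ is an $L$-scheme.
\end{num}

The following lemma plays the role that \cite[Lemma 1.2.6]{DF} plays for $\MW$-correspondences.

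\begin{lm}\label{lm:descent}
\begin{enumerate}
\item The functor $X\mapsto\tE\wedge RX_+$ extends to a colimit preserving functor $\Phi:\SHs(F)\to\SH(F)$.
\item For a smooth closed subscheme $Z\subset X$, there is a natural equivalence
\[
\Phi\big(X/(X\setminus Z)\big)\simeq\tE\wedge RX/(RX\setminus RZ).
\]
\end{enumerate}
\end{lm}

\begin{proof}
We use the universal property of $\SHs(F)$. We have $R\varnothing=\varnothing$ and $R(X\times\AA^1)\simeq RX\times\AA^2$. It remains to see that a Nisnevich distinguished square $Q$ is sent to a homotopy pushout. This can be checked on stalks, and only inert $S$ matter. For such $S$, we have $RQ(S)=Q(S_L)$. Since $S_L$ is henselian local, this square is a pushout of sets along an injection. This proves (1).

If $S$ is inert, a morphism $S_L\to X$ factors through $X\setminus Z$ exactly when its closed point does not map to $Z$. So the inclusion $R(X\setminus Z)\subset RX\setminus RZ$ is bijective on $S$-points, which gives (2).
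\end{proof}

\begin{df}
The diagonal defines a natural transformation $\tE\wedge(-)\to\Phi$ of functors from $\SHs(F)$ to $\SH(F)$. We denote its cofiber by $\Psi$, and the canonical map by $\iota:\Phi\to\Psi$.
\end{df}

\begin{num}\label{num:V}
Let $V=R\AA^1$, so that $V(F)=L$. We fix an $F$-basis $(1,v)$ of $L$. It identifies $V$ with $\AA^1\times\AA^1$, and the diagonal with the first axis. By Lemma \ref{lm:descent}, for any smooth quasi-projective $Y$,
\[
\Phi(T\wedge Y_+)=\tE\wedge T\wedge T\wedge RY_+ .
\]
The diagonal map from $\tE\wedge T\wedge Y_+$ is induced by $Y\to RY$ and by the zero section $S^0\to T$ of the second factor.

The scheme $R(\spec L)$ consists of a copy of $\spec L$ and of two rational points $e_1$ and $e_\sigma$, given by the two automorphisms of $L$. Hence $\tE\wedge R(\spec L)_+$ is the sum of two copies of $\tE$. If $y\in Y(L)$, the morphism $Ry$ sends $e_1$ and $e_\sigma$ to $y$ and to its conjugate $\bar y$, both viewed as rational points of $RY$.
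\end{num}

\begin{lm}\label{lm:values}
\begin{enumerate}
\item The map $\iota:\Phi(T\wedge Y_+)\to\Psi(T\wedge Y_+)$ is a split monomorphism. It is an equivalence for $Y=\spec L$.
\item There is a map $s:\Sigma T\to\Psi(T)$ such that, for every $u\in F^\times$,
\[
\Psi(m_u)\circ s=\langle u\rangle\,(s+\iota\circ[u]).
\]
Here $[u]:\Sigma T\to\tE\wedge T\wedge T$ is induced by the usual symbol $[u]:S^1\to\Sigma\GG\simeq T$.
\end{enumerate}
\end{lm}

\begin{proof}
The zero section $S^0\to T$ is homotopic to the section $1$, hence is null. So the diagonal map of Paragraph \ref{num:V} is zero. Its source is zero when $Y=\spec L$. This proves (1).

The cofiber sequence $(\GG)_+\to S^0\to T$ is equivariant for multiplication by $u$. It gives
\[
\Psi(T)=\tE\wedge T\wedge\Sigma(\GG)_+ .
\]
The morphism $R(m_u)$ multiplies both coordinates of $V$ by $u$. Therefore $\Psi(m_u)$ acts by $m_u$ on the factor $T$, and by translation on $(\GG)_+$. A point $a\in\GG(F)$ defines a map $s_a:\Sigma T\to\Psi(T)$, and we have just seen that $\Psi(m_u)\circ s_1=\langle u\rangle s_u$. On the other hand, $\iota$ is induced by the boundary map $T\to\Sigma(\GG)_+$, which is the inclusion of the reduced summand. Hence $s_u-s_1=\iota\circ[u]$, and we take $s=s_1$.
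\end{proof}

\subsection{The invariant of a collapse map}

\begin{df}
Let $x\in L\setminus F$, with collapse map $c_x:T\to T\wedge L_+$. We put $b_x=\iota^{-1}\circ\Psi(c_x)\circ s$. After cancelling the invertible object $\Sigma T$, this is an element of
\[
[S^0,\tE\wedge\GG\wedge R(\spec L)_+]_{\SH(F)}.
\]
\end{df}

\begin{prop}\label{prop:defect}
For every $u\in F^\times$, one has
\[
b_x=\langle u\rangle\big(b_{ux}+[u]\cdot(e_1+e_\sigma)\big).
\]
\end{prop}

\begin{proof}
We first compute $\Phi(c_x)$. Let $Z\subset\AA^1_F$ be the closed point defined by $x$. The rational points of $RZ\subset V$ are $x$ and $\sigma(x)$. On the components of $R(\AA^1\times\spec L)$ indexed by $e_1$ and $e_\sigma$, the coordinate $t-x$ becomes translation of $V$ by $-x$ and by $-\sigma(x)$. By Lemma \ref{lm:descent}(2), the two components of $\Phi(c_x)$ are thus induced by the maps
\[
(R\PP^1,\infty)\longrightarrow V/(V\setminus\{z\})\simeq V/(V\setminus\{0\}),\qquad z=x,\ \sigma(x).
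\]
These maps are defined for all $z\in V$, and form an algebraic family. They are therefore homotopic to the map for $z=0$, which is our identification of $\Phi(\PP^1,\infty)$ with $\Phi(T)$. Hence $\Phi(c_x)=e_1+e_\sigma$. The same holds for $c_{ux}$.

On $\Phi(T\wedge L_+)$, the map $\Phi(m_u)$ is $\langle u\rangle^2=1$. Applying $\Psi$ to (C4), we find $\Psi(c_x)=\Psi(c_{ux})\circ\Psi(m_u)$. We now compose with $s$, and use Lemma \ref{lm:values}(2) together with the relation $\Psi(c_{ux})\circ\iota=\iota\circ\Phi(c_{ux})$.
\end{proof}

\subsection{Computation in motives and $\MW$-motives}

\begin{num}\label{num:coker}
Let $\mathbb E$ be an object of $\SH(F)$ such that $[S^i,\mathbb E\wedge L_+]=0$ for $i<0$. Then
\begin{equation}\label{eq:coker}
[S^0,\tE\wedge\mathbb E]=\mathrm{coker}\big([S^0,\mathbb E\wedge L_+]\to[S^0,\mathbb E]\big).
\end{equation}
Indeed, the skeletal filtration of $\cE_+$ starts with $L_+$, and its $n$-th quotient is a sum of copies of $\Sigma^nL_+$. As $S^0$ is compact, $[S^{-1},\mathbb E\wedge\cE_+]$ vanishes and $[S^0,\mathbb E\wedge L_+]$ surjects onto $[S^0,\mathbb E\wedge\cE_+]$. The same argument applies in the category $\DMt(F)$ of $\MW$-motives of \cite[\S 3.3]{DF}, which receives a monoidal functor from $\SH(F)$.
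\end{num}

\begin{prop}\label{prop:criterion}
Let $L_0=F_0(x)$ be a separable quadratic extension of a field $F_0$. Let $Y$ be a smooth projective equidimensional $F_0$-scheme, and let $y\in Y(L_0)$. Assume that the zero-cycle $[y]+[\bar y]$ is not in the image of the norm
\[
\CH_0\big((RY)_{L_0}\big)\to\CH_0(RY).
\]
Put $F=F_0(u)$ and $L=L_0(u)$, with $u$ transcendental. Then the maps $y\circ c_x$ and $y\circ c_{ux}$ from $T$ to $T\wedge(Y_F)_+$ are distinct in $\SHs(F)$.
\end{prop}

\begin{proof}
Suppose that they are equal. We have $\Psi(y\circ c_x)\circ s=\iota\circ(Ry)_*b_x$, and similarly for $ux$. By Lemma \ref{lm:values}(1), it follows that $(Ry)_*(b_x-b_{ux})=0$.

Let $X=RY$ and $n=\dim X$. We pass to motivic homology, by taking $\mathbb E=\mathrm H\ZZ\wedge\GG\wedge(X_F)_+$. By Poincar\'e duality, $[S^i,\mathbb E\wedge L_+]=\HH^{2n+1-i}(X_L,\ZZ(n+1))$, and this group vanishes for $i<0$. Proposition \ref{prop:defect} and \eqref{eq:coker} now show that
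\[
\{u\}\cdot([y]+[\bar y])\in\HH^{2n+1}(X_F,\ZZ(n+1))
\]
is a norm from $X_L$. The residue at $u=0$ commutes with norms, and sends this class to $\pm([y]+[\bar y])\in\CH_0(X)$. This contradicts the assumption.
\end{proof}

The group used in this proof is killed by $2$. Over a real field, $\MW$-motivic cohomology gives more.

\begin{prop}\label{prop:real}
Let $F$ be formally real and let $L=F(i)$, with $i^2=-1$. Then $c_i-c_{-i}$ has infinite order in $[T,T\wedge L_+]_{\SHs(F)}$.
\end{prop}

\begin{proof}
After a base change, we may assume that $F$ is real closed. By \cite[Theorem 4.2.4]{DF}, the $\MW$-motivic cohomology $\HH^{j,1}_{\MW}$ of a field is $\KMW_1$ for $j=1$, and vanishes for $j>1$. Since $L_+$ is self-dual, \eqref{eq:coker} shows that $[S^0,\tE\wedge\GG]_{\DMt(F)}$ is the cokernel of a homomorphism $\KMW_1(L)\to\KMW_1(F)$.

The signature defines a homomorphism $\KMW_1(F)\to \mathrm I(F)\simeq\ZZ$, which sends $[-1]$ to $1$ and turns the action of $\langle-1\rangle$ into a change of sign. It factors through the cokernel, because $\KMW_1(L)=L^\times$ is divisible. Let $n_x\in\ZZ$ be the image of the $e_1$-component of $b_x$. Proposition \ref{prop:defect}, with $u=-1$, gives $n_i=-(n_{-i}+1)$. Hence $n_i-n_{-i}$ is odd. This integer is the image of $c_i-c_{-i}$ under a group homomorphism.
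\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{A zero-cycle which is not a norm}

\begin{num}\label{num:A}
Let $p$ be a prime. Choose two distinct imaginary quadratic fields $K_1$ and $K_2$ in which both $2$ and $p$ split. Let $E_j$ be the reduction over $\bar\FF_p$ of an elliptic curve over $\bar\QQ$ with complex multiplication by the ring of integers of $K_j$. By Deuring's theorem, $E_j$ is ordinary and has the same endomorphism ring \cite[Chapter 13]{Lang}.

The two primes above $2$ split the $2$-divisible group of $E_j$ as a product $G_j\times G'_j$ of groups of height one. We label them so that $G_j\simeq\QQ_2/\ZZ_2$; this is a condition only if $p=2$. Let $A$ be the quotient of $E_1\times E_2$ by the diagonal subgroup $\ZZ/2\subset G_1[2]\times G_2[2]$. For odd $p$, the same construction over $\bar\QQ$ gives an abelian surface with good reduction $A$, which we also denote by $A$.

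We put $X=A\times A$ and write $\tau$ for the exchange of the two factors. A correspondence in $\CH^4(X\times X)$ is called \emph{degenerate} if it is supported on $D\times X$ for some divisor $D\subset X$.
\end{num}

\begin{lm}\label{lm:cycle}
Over no algebraically closed field of definition of $A$ is there a relation
\[
\mathrm{id}+\tau=\xi+\tau\xi\tau+\zeta
\]
in $\CH^4(X\times X)$ with $\zeta$ degenerate.
\end{lm}

\begin{proof}
Such a relation can be spread out and specialized, first to the algebraic closure of the prime field, and then from $\bar\QQ$ to $\bar\FF_p$ \cite[\S 20.3]{Fulton}. Degenerate correspondences remain degenerate. We may thus work over $\bar\FF_p$. Choose a finite field $\FF_q$ over which all the data are defined, including the components of $D$.

Let $\HH^*$ denote \'etale cohomology with coefficients in $\Lambda=\ZZ_2$ if $p\neq2$, and crystalline cohomology over $\Lambda=W(\bar\FF_2)$ if $p=2$. In both cases the cohomology of an abelian variety is free over $\Lambda$, and satisfies the K\"unneth formula. Correspondences defined over $\FF_q$ act on it and commute with the Frobenius endomorphism (see \cite{Gros} for integral cycle classes when $p=2$).

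The $2$-divisible group of $A$ is $G\times G'_1\times G'_2$, with $G=(G_1\times G_2)/(\ZZ/2)$. Let $H$ be the direct summand of $\HH^1(A)$ attached to $G$. It is the $\Lambda$-dual of the Tate module $\ZZ_2^2+\ZZ_2(\frac12,\frac12)$. The involution $g=(1,-1)$ exchanges the basis vectors $(\frac12,\frac12)$ and $(\frac12,-\frac12)$ of that module. Therefore
\[
W=H\otimes H\subset\HH^1(A)\otimes\HH^1(A)\subset\HH^2(X)
\]
has a basis which $g\otimes g$ permutes without fixed points. It follows that every endomorphism of $W$ commuting with $g\otimes g$ has its trace in $2\Lambda$.

Frobenius acts on the lines attached to $G_j$ and $G'_j$ by scalars $\lambda_j$ and $q/\lambda_j$, where $\lambda_j\in K_j\subset\QQ_2$. Since $E_j$ is ordinary, no non-zero power of $\lambda_j$ is rational. As $K_1\cap K_2=\QQ$, the numbers $\lambda_1$, $\lambda_2$ and $q$ are multiplicatively independent. Hence $W[\frac12]$ is exactly the sum of the eigenspaces of $\HH^1(A)\otimes\HH^1(A)[\frac12]$ for the three distinct eigenvalues $\lambda_1^2$, $\lambda_1\lambda_2$ and $\lambda_2^2$. On these eigenspaces, $g\otimes g$ acts by $1$, $-1$ and $1$.

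For a correspondence $\gamma$ defined over $\FF_q$, let $\gamma_W$ be the restriction of $\gamma^*$ to $W$, followed by the K\"unneth projection to $\HH^1(A)\otimes\HH^1(A)$. This map commutes with Frobenius, and $W$ is a direct summand. So $\gamma_W$ is an endomorphism of $W$ commuting with $g\otimes g$, and $\tr(\gamma_W)\in2\Lambda$.

Using an alteration of $D$, one sees that $\zeta^*$ maps $\HH^2(X)[\frac12]$ into the span of the classes of the components of $D$. Frobenius acts on this span by $q$, so $\zeta_W=0$. The map $\tau^*$ commutes with the K\"unneth projection, and acts on $W$ by $a\otimes b\mapsto-b\otimes a$, with trace $-2$. Taking traces in the relation, we obtain
\[
4-2=2\tr(\xi_W)\in4\Lambda ,
\]
which is absurd.
\end{proof}

\begin{prop}\label{prop:notnorm}
Let $k'$ be a field over which $A$ is defined. Let $L_0=k'(X)$, let $F_0$ be the subfield fixed by $\tau$, and let $y\in A(L_0)$ be the first projection. Then $A_{F_0}$ and $y$ satisfy the assumption of Proposition \ref{prop:criterion}.
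\end{prop}

\begin{proof}
We have $(RA_{F_0})_{L_0}=X_{k'(X)}$. The group of zero-cycles of this scheme is the quotient of $\CH^4(X\times X)$ by the degenerate correspondences. The points $y$ and $\bar y$ give the classes of $\mathrm{id}$ and $\tau$. The Galois involution acts on the field $k'(X)$ and exchanges the factors of the Weil restriction, so it is given by $\xi\mapsto\tau\xi\tau$. If $[y]+[\bar y]$ were the norm of the class of $\xi$, restriction to $L_0$ would give $\mathrm{id}+\tau=\xi+\tau\xi\tau$ modulo degenerate correspondences. Lemma \ref{lm:cycle} excludes this.
\end{proof}

\subsection{The conjectures of Morel and of Bachmann--Yakerson}

\begin{thm}\label{thm:main}
Let $k$ be any perfect field. There exist a smooth projective $k$-scheme $Y$, a finitely generated extension $F/k$, a separable quadratic extension $L=F(x)$ and an element $u\in F^\times$ such that the maps
\[
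\Tr_x,\ \Tr_{ux}:M^Y_{-1}(L)\to M^Y_{-1}(F)
\]
are distinct. In particular, Conjecture \ref{conj:Morel} is false over $k$. If $k$ is formally real, it is false for a sheaf of $\QQ$-vector spaces and the extension $k(i)/k$.
\end{thm}

\begin{proof}
In Paragraph \ref{num:A}, take for $p$ the characteristic of $k$ if it is positive, and $p=3$ otherwise. Then $A$ is defined over a finite extension $k'$ of $k$. Let $Y$ be $A$, regarded as a smooth $k$-scheme. Propositions \ref{prop:notnorm} and \ref{prop:criterion} provide $F\supset k'$, $L=F(x)$, $u$ and $y\in A(L)$ such that $y\circ c_x\neq y\circ c_{ux}$, as maps to $T\wedge(A\times_{k'}F)_+$. This object is a direct summand of $T\wedge(Y_F)_+$. Under \eqref{eq:universal}, the point $y$ defines an element $\alpha\in M^Y_{-1}(L)$, and the two maps are $\Tr_x(\alpha)$ and $\Tr_{ux}(\alpha)$.

If $k$ is formally real, we take instead $Y=\spec k(i)$ and the sheaf $M^Y\otimes\QQ$, and we apply Proposition \ref{prop:real}.
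\end{proof}

\begin{rem}
Changing the normalization of the transfers does not help. Multiplication by $a\in L^\times$ is an automorphism of $T\wedge L_+$. It acts on the two summands of $\Phi(T\wedge L_+)$ through linear automorphisms of $V$, hence trivially in motivic homology. The proof therefore shows that $\Tr_x(\langle a\rangle\alpha)\neq\Tr_{ux}(\langle a'\rangle\alpha)$ for all $a,a'\in L^\times$.
\end{rem}

\begin{num}
Let $\SHs(k)(d)\subset\SHs(k)$ and $\SH(k)(d)\subset\SH(k)$ be the localizing subcategories generated by the objects $\GG^{\wedge d}\wedge U_+$, for $U$ smooth. Each has a $t$-structure whose non-negative part is generated by these objects under colimits and extensions. Stabilization has a right adjoint $\omega^\infty:\SH(k)(d)\to\SHs(k)(d)$. The conjecture of Bachmann and Yakerson \cite{BY}, in the form considered in \cite{Bachmann}, is that $\omega^\infty$ induces an equivalence of hearts for every $d\geq1$.
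\end{num}

\begin{cor}\label{cor:BY}
For every perfect field $k$, the heart of $\SHs(k)(1)$ contains an object which is not in the essential image of $\omega^\infty$. Thus the conjecture of Bachmann and Yakerson is false for $d=1$.
\end{cor}

\begin{proof}
We keep the notation of Theorem \ref{thm:main}. Let $E$ be the truncation of $\GG\wedge Y_+$ to the heart of $\SHs(k)(1)$. The fiber of $\GG\wedge Y_+\to E$ is built by colimits and extensions from objects $\Sigma\GG\wedge U_+$. Its homotopy sheaves therefore vanish in degrees $\leq0$. As in Paragraph \ref{num:universal}, we get $[T\wedge K_+,\Sigma E]=M^Y_{-1}(K)$ for $K=F$ and $K=L$.

Suppose that $E=\omega^\infty(\mathbb E)$. By adjunction, these groups and the maps induced by $c_x$ and $c_{ux}$ can be computed after $\PP^1$-stabilization. There $c_x=c_{ux}$ (Remark \ref{rem:framed}), so that $\Tr_x=\Tr_{ux}$. This contradicts the theorem.
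\end{proof}

\subsection{Comparison with the Rost--Schmid complex}

\begin{num}\label{num:cone}
Let $M$ be strictly $\AA^1$-invariant, let $E=F(x)$ be a finite separable extension, and let $\alpha\in M_{-1}(E)$. In the plane $\AA^2_F$ with coordinates $(t,w)$, let $C$ be the image of the line $\{t=wx\}\subset\AA^2_E$. This cone is finite over the $w$-axis, hence closed in $\PP^1\times\AA^1$. It meets $\{w=0\}$ only at the origin $o$.

Where $w$ is invertible, $wx$ is a generator in the sense of Paragraph \ref{num:collapse}. Thus $\alpha$ defines a class
\[
\tilde\alpha\in\HH^1_{C\setminus o}(\PP^1_F\times\GG,M).
\]
Its image in $\HH^1(\PP^1_F\times\GG,M)=M_{-1}(\mathbb G_{m,F})$ is $\Tr_{wx}(\alpha)$.
\end{num}

\begin{lm}\label{lm:cone}
The class $\tilde\alpha$ extends to $\HH^1_C(\PP^1_F\times\AA^1,M)$ if and only if the section $\Tr_{wx}(\alpha)$ is constant.
\end{lm}

\begin{proof}
The boundary maps of the localization sequences form a commutative square
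\[
\xymatrix@R=18pt{
\HH^1_{C\setminus o}(\PP^1_F\times\GG,M)\ar[r]\ar[d] & \HH^2_o(\PP^1_F\times\AA^1,M)\ar[d]\\
\HH^1(\PP^1_F\times\GG,M)\ar[r] & \HH^2_{\PP^1\times0}(\PP^1_F\times\AA^1,M).
}
\]
By purity, the right vertical map is $\HH^1_0(\PP^1_F,M_{-1})\to\HH^1(\PP^1_F,M_{-1})$, which is an isomorphism. Hence $\tilde\alpha$ extends if and only if $\Tr_{wx}(\alpha)$ comes from $\HH^1(\PP^1_F\times\AA^1,M)=M_{-1}(F)$.
\end{proof}

\begin{num}
Let $d^0$ and $d^1$ be the differentials of the Cousin complex of $M$ on the local scheme of $\AA^2_F$ at $o$. In the Rost--Schmid complex of \cite[Chapter 5]{Morel12}, the map $d^1$ is replaced by an explicit map $d'$. On the summand attached to a curve, one passes to the normalization, takes residues (twisted by the relative canonical bundle), and transfers them to $M_{-2}(F)$. For a smooth curve, $d'$ agrees with $d^1$ by purity.
\end{num}

\begin{cor}\label{cor:RS}
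For the sheaf $M=M^Y$ and the field $F$ of Theorem \ref{thm:main}, one has $d'\circ d^0\neq0$.
\end{cor}

\begin{proof}
Choose $\alpha$ with $\Tr_x(\alpha)\neq\Tr_{ux}(\alpha)$. By Lemma \ref{lm:cone}, $d^1\tilde\alpha\neq0$. The normalization of $C$ is the line $\{t=wx\}\subset\AA^2_L$. Its relative canonical bundle is its normal bundle, which is trivialized by the equation $t-wx$. In this trivialization $\tilde\alpha$ is the constant section $\alpha$. It has no residue, so $d'\tilde\alpha=0$.

On the summand attached to the line $\{w=0\}$, the map $d^1=d'$ is the residue $M_{-1}(F(t))\to M_{-2}(F)$, which is onto. Choose $\gamma$ in this summand with $d^1\gamma=-d^1\tilde\alpha$. By exactness of the Cousin complex, $\tilde\alpha+\gamma=d^0f$ for some $f$. Then $d'd^0f=-d^1\tilde\alpha\neq0$.
\end{proof}

\begin{rem}
The corollary concerns only the explicit description of one differential. The Cousin complex is still a resolution. When $M$ is a term of a homotopy module, for instance $\sKMW_n$, the class $\tilde\alpha$ always extends, by Remark \ref{rem:framed}.
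\end{rem}

\section{Independence of the generators}\label{sec:positive}

\subsection{Reduction to quadratic extensions}

\begin{thm}\label{thm:quadratic}
For a strictly $\AA^1$-invariant sheaf $M$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] For every separable quadratic extension $F(x)/F$ and every $u\in F^\times$, one has $\Tr_x=\Tr_{ux}$ on $M_{-1}$.
\item[(ii)] For every finite separable extension $E/F$, the map $\Tr_{x_1,\ldots,x_r}:M_{-1}(E)\to M_{-1}(F)$ is independent of the generators.
\end{enumerate}
\end{thm}

It is clear that (ii) implies (i). The converse follows, by induction on $r$, from the next two lemmas. In both we assume (i). By passing to the colimit, (i) then holds also for fields which are not finitely generated.

\begin{lm}\label{lm:simple}
For a separable extension $E=F(x)$, the map $\Tr_x$ does not depend on $x$. We denote it by $\Tr_{E/F}$.
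\end{lm}

\begin{proof}
Let $B$ be the affine space $R_{E/F}\AA^1$, and let $z\in\OO(B_E)$ be the tautological element. Let $U\subset B$ be the open subscheme over which $z$ is a generator. Over a separable closure of $F$, the complement of $U$ is the union of the hyperplanes $z_i=z_j$. For $\alpha\in M_{-1}(E)$, the section $\Tr_z(\alpha)\in M_{-1}(U)$ takes the value $\Tr_x(\alpha)$ at $x\in U(F)$. It suffices to show that this section extends to $B$, since it is then constant.

Let $\OO$ be the henselization of $B$ at a generic point of $B\setminus U$, and let $K$ be its fraction field. On the geometric closed fiber of $E\otimes_F\OO$, the function $z$ takes the same value at exactly one pair of points. This pair is Galois stable. As $\OO$ is henselian, we get a decomposition $E\otimes_F\OO=Q\times Q'$, where $Q$ has degree two and $z$ generates $Q'$. By (C2), the element $\Tr_z(\alpha)\in M_{-1}(K)$ is the sum of the contributions of $Q$ and $Q'$. The second one is defined over $\OO$.

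If $Q=\OO\times\OO$, the first contribution is the sum of the two components of $\alpha$, by (C2) and (C3). Otherwise $Q\otimes_\OO K$ is a field. Choose $x'$ with $Q=\OO\oplus\OO x'$, and write $z=a+bx'$ in $Q$, with $b\neq0$. By (C3) and (i), we have $\Tr_z=\Tr_{bx'}=\Tr_{x'}$ over $K$. The last map is defined over $\OO$. In both cases the contribution of $Q$ lies in $M_{-1}(\OO)$, and we conclude by Paragraph \ref{num:basic}.
\end{proof}

\begin{lm}
For finite separable extensions $F\subset E_1\subset E$, one has $\Tr_{E/F}=\Tr_{E_1/F}\circ\Tr_{E/E_1}$.
\end{lm}

\begin{proof}
Write $E_1=F(x_1)$ and $E=E_1(x_2)$, and let $\alpha\in M_{-1}(E)$. Let $C\subset\AA^2_{E_1}$ be the image of the line $\{t=x_1+wx_2\}$. This is a translate of the cone of Paragraph \ref{num:cone} for the extension $E/E_1$. By Lemmas \ref{lm:simple} and \ref{lm:cone}, the class $\tilde\alpha$ extends to a class $\beta\in\HH^1_C(\PP^1_{E_1}\times\AA^1,M)$. Let
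\[
\beta_0\in\HH^1_{x_1}(\PP^1_{E_1},M)=M_{-1}(E_1)
\]
be its restriction to $w=0$. We forget supports and compare the fibers at $w=0$ and $w=1$. Homotopy invariance gives $\beta_0=\Tr_{E/E_1}(\alpha)$.

The fiber of $C$ at $w=0$ is an infinitesimal thickening of the point $t=x_1$ of $\AA^1_{E_1}$. The morphism $\AA^1_{E_1}\to\AA^1_F$ is \'etale, with trivial residue extension at this point. It therefore embeds that fiber. By Nakayama's lemma, the finite morphism $C\to\AA^2_F$ is a closed immersion over an open neighborhood $S$ of $w=0$ in $\AA^1_F$.

By excision, $\beta$ defines a class on $\PP^1_S$ supported on the image of $C$, and hence an element $\theta\in M_{-1}(S)$. The generic value of $\theta$ is $\Tr_{x_1+wx_2}(\alpha)$, which equals $\Tr_{E/F}(\alpha)$ by Lemma \ref{lm:simple}. So $\theta$ is the constant section $\Tr_{E/F}(\alpha)$. Its value at $w=0$ is $\Tr_{x_1}(\beta_0)$, by construction.
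\end{proof}

\subsection{Inverting $2$}

\begin{thm}\label{thm:nonreal}
Assume that $k$ is not formally real. Then every strictly $\AA^1$-invariant sheaf without $2$-torsion satisfies the conditions of Theorem \ref{thm:quadratic}.
\end{thm}

\begin{proof}
Let $L=F(x)$ be separable quadratic, and put $\delta=\Tr_x(\alpha)-\Tr_{ux}(\alpha)\in M_{-1}(F)$. By (C1)--(C3), the restriction of $\delta$ to $L$ is zero. Let $c\in[T,T]=\GW(F)$ be the composite of $c_x$ with the projection $T\wedge L_+\to T$. Then $c\cdot\delta=\Tr_x(\delta_L)=0$.

The form $c$ has rank two, since it becomes equal to $2$ over $L$. As $F$ is not formally real, the elements of rank zero in $\GW(F)$ are nilpotent. Hence $c$ is invertible in $\GW(F)[\frac12]$, and $\delta$ is killed by a power of $2$. But $M_{-1}(F)$ is a direct summand of $M(\mathbb G_{m,F})$, so it has no $2$-torsion.
\end{proof}

Together with the last assertion of Theorem \ref{thm:main}, this settles the conjecture away from the prime $2$ in characteristic zero.

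\begin{cor}
For a field $k$ of characteristic zero, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] Conjecture \ref{conj:Morel} holds for all strictly $\AA^1$-invariant sheaves of $\ZZ[\frac12]$-modules.
\item[(ii)] It holds for all strictly $\AA^1$-invariant sheaves of $\QQ$-vector spaces.
\item[(iii)] The field $k$ is not formally real.
\end{enumerate}
\end{cor}

\end{document}
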